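\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\newcommand{\dd}{\mathbf d}
\newcommand{\cs}{\mathcal S}
\newcommand{\cb}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Uniqueness of all tangent flows in dimension one]{Uniqueness of all tangent flows in one-dimensional Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that tangent flows of one-dimensional integral Brakke flows are unique, in every codimension. The limit may be non-compact, singular and of any multiplicity. The rescaled flow converges at an iterated logarithmic rate, and at a logarithmic rate if the limit is compact. In higher dimensions we obtain uniqueness of compact tangent flows of any multiplicity for rotationally symmetric flows, provided the limit avoids the axis. The main step is a gradient inequality for the Gaussian length of integral varifolds which gains a power of a logarithm. The usual power gain is false in this generality.
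\end{abstract}

\maketitle

\section{Introduction}
Let $(\mu_t)_{t\in(t_1,0)}$, where $-\infty\le t_1<0$, be an integral $n$-Brakke flow in $\R^{n+k}$, $k\ge1$, see \cite{Brakke,Ilmanen}. We assume throughout that the area ratios are bounded,
\begin{equation}\label{eq:ratio}
\mu_t(B_r(x))\le\Lambda r^n\qquad\text{for all }x,r,t.
\end{equation}
The rescaled flow is $\tilde\mu_\tau(A)=(-t)^{-n/2}\mu_t(\sqrt{-t}\,A)$, with $\tau=-\log(-t)$. Put
$$\rho(x)=e^{-|x|^2/4},\qquad F(\mu)=\int\rho\,d\mu,\qquad \Phi=\vec H+\frac{x^\perp}{2}.$$
By Huisken's monotonicity formula \cite{Huisken}, $F(\tilde\mu_\tau)$ is non-increasing. Its limit is $(4\pi)^{n/2}$ times the Gaussian density at $(0,0)$. A \emph{shrinker} is an integral varifold with $\Phi=0$. The tangent flows at $(0,0)$, which we consider for negative times, are the flows $\sqrt{-t}\cdot\Sigma$, where the shrinker $\Sigma$ is a subsequential limit of $\tilde\mu_\tau$ as $\tau\to\infty$. Weak convergence of measures satisfying \eqref{eq:ratio} is metrized by
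$$\dd(\mu,\mu')=\sup\Big\{\int\chi\rho\,d\mu-\int\chi\rho\,d\mu'\ :\ \chi\in C^\infty,\ |\chi|\le1,\ |\nabla\chi|\le1\Big\}.$$

Schulze \cite{Schulze} proved that if one such $\Sigma$ is closed, smoothly embedded and of multiplicity one, then it is the only one, and the convergence has rate $\tau^{-\alpha}$. For $n=1$ we remove all of these hypotheses.

\begin{theorem}\label{thm:main}
Let $n=1$. There are $C,\beta>0$, depending only on $k$ and $\Lambda$, such that for all $\tau_1<\tau_2$
\begin{equation}\label{eq:main}
\dd(\tilde\mu_{\tau_1},\tilde\mu_{\tau_2})\le C\big(\log(2+1/\Delta)\big)^{-\beta},\qquad \Delta=F(\tilde\mu_{\tau_1})-F(\tilde\mu_{\tau_2}).
\end{equation}
There is a shrinker $\Sigma$ such that, for all large $\tau$,
$$\dd(\tilde\mu_\tau,\Sigma)\le C(\log\tau)^{-\beta}.$$
If $\Sigma$ has compact support, then $\dd(\tilde\mu_\tau,\Sigma)\le\tau^{-\alpha}$ for some $\alpha>0$ and all large $\tau$.
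\end{theorem}

For $\Delta=0$ the right hand side of \eqref{eq:main} is read as zero. The estimate contains a stability statement of the kind proved in \cite[Theorem 1.1]{Schulze}. Indeed, if $\tilde\mu_{\tau_1}$ is close to any shrinker $\Sigma_0$ and the Gaussian density at $(0,0)$ is at least that of $\Sigma_0$, then $\Delta\le\dd(\tilde\mu_{\tau_1},\Sigma_0)$. So the rescaled flow never leaves a small neighbourhood of $\Sigma_0$.

\begin{corollary}\label{cor:main}
An integral $1$-Brakke flow with bounded length ratios in an open subset of $\R^{1+k}$ has exactly one tangent flow at each space-time point. An ancient flow in $\R^{1+k}$ satisfying \eqref{eq:ratio} has exactly one tangent flow at $t=-\infty$. The Gaussian densities of all these tangent flows lie in a finite set which depends only on $k$ and $\Lambda$.
\end{corollary}

In higher dimensions the method applies under a symmetry assumption.

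\begin{theorem}\label{thm:sym}
Let $n\ge2$, and let the flow be invariant under the action of $O(n)$ on the first factor of $\R^n\times\R^k$. Suppose that one tangent flow at $(0,0)$ is $\sqrt{-t}\cdot\Sigma$, where the support of $\Sigma$ is compact and disjoint from $\{0\}\times\R^k$. Then $\dd(\tilde\mu_\tau,\Sigma)\le\tau^{-\alpha}$ for some $\alpha>0$ and all large $\tau$.
\end{theorem}

Again $\Sigma$ may be singular and have any multiplicity. We do not prove uniqueness for general flows with $n\geq2$.

Since \cite{Schulze}, uniqueness has been shown for round cylinders by Colding and Minicozzi \cite{CM}, for further cylinders by Zhu \cite{Zhu}, for asymptotically conical shrinkers by Chodosh and Schulze \cite{CS} and Lee and Zhao \cite{LZ}, and for certain minimal cones and cylinders over them by Fang and Han \cite{FH}. A recent preprint of OpenAI \cite{OAI} treats the first singular time of closed embedded surfaces in $\R^3$. All of these results concern limits of multiplicity one.

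In dimension one, Tonegawa and Wickramasekera \cite{TW} treated the static triple junction, and Pluda and Pozzetta \cite{PP} compact non-degenerate blow-ups of planar networks. Choi, Seo, Su and Zhao \cite{CSSZ} treated the tangent flow at $-\infty$ of embedded plane curves. Uniqueness of blow-ups for the network flow is posed in \cite[Problem 8.25]{MNPS}. Corollary \ref{cor:main} gives it, in the sense of varifolds, away from fixed end-points. It also covers all singularities of closed curves in $\R^{1+k}$. The elliptic counterpart is the work of Allard and Almgren \cite{AA}, which we use.

As in \cite{Simon,Schulze}, convergence follows from a gradient inequality for $F$. Two new difficulties arise. First, a time slice may have arbitrarily many junctions. In section \ref{sec:arcs} we show that it is nevertheless a sum of boundedly many almost geodesic arcs. The argument regards nearly parallel strands as colliding particles, and is inspired by the collision bounds of \cite{Vaserstein,BFK}. Second, the strands of a multiple ray may turn back at a large distance, as in the cusps studied by Angenent and Vel\'azquez \cite{AV}. This destroys the usual inequality, see Remark \ref{rem:sharp}. In section \ref{sec:grad} we show that the distant part acts on the rest like a web of short cables under tension, and deduce a logarithmic inequality. Replacing a web by pairwise cables is an idea from \cite{BMMS}. Exponentially small effects of the ends are also the main issue in \cite{OAI}, where they are handled by complex analysis. Section \ref{sec:conv} contains the proofs of the results above.

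\section{Decomposition into arcs}\label{sec:arcs}
In this section $\rho$ is any positive real analytic function on an open set $O\subset\R^{1+k}$, and $\Phi=\vec H-(\nabla\log\rho)^\perp$. Constants may depend on $k$, $\Lambda$, $\rho$ and a compact subset of $O$ in which we work. A \emph{varifold} $V$ is an integral $1$-varifold with $\vec H\in L^2_{\rm loc}$ whose weight $\mu$ satisfies \eqref{eq:ratio}. We write $M$ for its support and $T$ for its unit tangent, with a sign chosen as convenient. For compactly supported $X$,
\begin{equation}\label{eq:fv}
\int(\dv_TX+X\cdot\nabla\log\rho)\rho\,d\mu=-\int\Phi\cdot X\,\rho\,d\mu .
\end{equation}
We use the following standard facts, see \cite{SimonGMT} and \cite[5.8]{Brakke}.
\begin{itemize}
\item[(a)] $\vec H\perp T$ almost everywhere, and the density is at least one on all of $M$. Hence for smooth $g$ and compact $E$ the compact set $g(M\cap E)\subset\R$ has measure at most $\int_E|\nabla_Tg|\,d\mu$.
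\item[(b)] Almost every level $\{g=s\}$ is \emph{regular}: it meets $M$ transversally in a locally finite set of points $p$, with multiplicities $m_p$, and restricting $V$ to $\{g<s\}$ adds the term $\sum m_pT_p\cdot X(p)$ to the first variation. Here $T_p\cdot\nabla g>0$. Points are always counted with multiplicity.
\item[(c)] $\mu(B_s(y))/s\le\mu(B_r(y))/r+C\int_{B_r(y)}|\vec H|\,d\mu$ for $s<r$.
\item[(d)] If $\int|\Phi_j|\,d\mu_j\to0$, a subsequence of $V_j$ converges to a varifold with $\Phi=0$, and the supports converge locally in Hausdorff distance.
\end{itemize}
A varifold with $\Phi=0$ is stationary for the metric $\rho^2dx^2$. By \cite{AA} it is locally a finite sum of geodesic arcs.

A Lipschitz arc $\gamma$, parametrized by Euclidean arclength, is \emph{$\eta$-geodesic} if
$$\Big|\gamma'(s')-\gamma'(s)-\int_s^{s'}(\nabla\log\rho)^\perp\Big|\le\eta\qquad\text{for almost all }s,s'.$$
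Given $\delta>0$, we call $V$ \emph{$K$-simple} on a set $E$ if the restriction of $\mu$ to $E$ is the sum of the length measures of at most $K$ arcs, each of which is $K\delta$-geodesic. By \eqref{eq:ratio} and the coarea formula, a sphere, or a hyperplane within a ball, can be moved by a fixed fraction of the radius so that it meets the arcs a bounded number of times. Cutting along such sets, we can restrict decompositions and patch finitely many overlapping ones, with a controlled increase of $K$. We do so without further comment.

\begin{lemma}\label{lem:slope}
Let $V$ have bounded support in a slab $\{x_1\in I\}$, with $\int|\vec H|\,d\mu\le\eps$. Suppose that two regular levels of $x_1$ contain at most $m$ points each, and that $|T-e_1|\le\eps$ at these points. Then $|T-e_1|\le C(m,k)\eps$ almost everywhere between the two levels.
\end{lemma}
\begin{proof}
Let $e\perp e_1$ be a unit vector. Restrict $V$ to the region between the two levels and below a regular level $\{x\cdot e=s\}$, and test with the constant field $e$. This gives $\sum_{p\cdot e=s}m_p|T_p\cdot e|\le(2m+1)\eps$. By the coarea formula, almost every point with $T\cdot e\ne0$ lies on such a level.
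\end{proof}

\begin{lemma}\label{lem:tube}
For every $m$ there are $\eps>0$ and $K$ with the following property. Let $V$ have bounded support in a slab $\{x_1\in I\}$, where $I$ is an open interval with $|I|\le\eps$. Suppose that some regular level of $x_1$ has at most $m$ points, that $|T-e_1|\le\eps$ almost everywhere, and that $\int|\vec H|\,d\mu\le\eps$ and $\int|\Phi|\,d\mu\le\delta$. Then $V$ is $K$-simple on the slab.
\end{lemma}
\begin{proof}
In this proof $C$ does not depend on $\eps$, and $t$ denotes the coordinate $x_1$.

\emph{Strands.} Testing with $e_1$ shows that $\sum m_pT_p\cdot e_1$ varies by at most $\eps$ among regular levels. So all of them have the same number of points, which we may call $m$. The same argument applies to any relatively open and closed part of $M$ between two regular levels $t<t'$. By (a), each coordinate projection of $M\cap\{t\le x_1\le t'\}$ has measure at most $C(t'-t)$. Hence this set splits into such parts of diameter at most $C(t'-t)$. The unordered $m$-tuple of points on a level is therefore a Lipschitz function of $t$. By \cite[Proposition 1.2]{DS}, $V$ is the sum of $m$ Lipschitz graphs $\gamma_i:I\to\R^{1+k}$.

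Put $T_i=\gamma_i'/|\gamma_i'|$ and $h_i=|\gamma_i'|\vec H(\gamma_i)$. Then $h_i\perp T_i$ and $h_i=G(\gamma_i,T_i)+\varphi_i$, where $G$ is a fixed Lipschitz function and $\varphi=\sum|\varphi_i|$ has integral at most $\delta$.

Call a set $c$ of strands \emph{isolated} on an open interval $J$ if they do not meet the other strands over $J$. For such $c$, the test fields $\zeta(x_1)e$ and $\zeta(x_1)x$ give, in the sense of distributions,
$$\Big(\sum_cT_i\Big)'=\sum_ch_i,\qquad\Big(\sum_c\gamma_i\cdot T_i\Big)'=\sum_c(\gamma_i'\cdot T_i+\gamma_i\cdot h_i).$$
Let a bar denote the mean over $c$, and form the tuples
$$w=(\gamma_i-\bar\gamma),\qquad\pi=(T_i-\bar T),\qquad b=(h_i-\bar h).$$
Then $|w'-\pi|\le C\eps|\pi|$ and $|b|\le C(|w|+|\pi|+\varphi)$. Since $|\pi|^2=|c|(1-|\bar T|^2)$ and $h_i\perp T_i$, we find
$$(|\pi|^2)'=2\langle\pi,b\rangle,\qquad\langle w,\pi\rangle'=\langle w',\pi\rangle+\langle w,b\rangle.$$
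Consequently $(|w-t\pi|^2)'=2\langle w-t\pi,w'-\pi-tb\rangle$, for any choice of the origin of $t$. The absolutely continuous representatives thus satisfy
\begin{equation}\label{eq:virial}
\big||\pi|'\big|\le|b|,\qquad\big||w-t\pi|'\big|\le C\eps|\pi|+|t||b|.
\end{equation}

We prove by induction on $|c|$ that $J$ can be cut into boundedly many intervals on which all strands of $c$ are $K\delta$-geodesic. Call $c$ \emph{connected} on an open interval if the union of its strands over that interval is connected. If $c$ is not connected on $J$, it splits into smaller isolated sets and we are done. Otherwise let $U=\sup_J|\pi|$. On any subinterval $J'$ on which $c$ is connected we have $|w|\le CU|J'|$. In particular $\int_J|b|\le C(\eps U+\delta)$.

If $\eps U\le\delta$, then $|w|+|\pi|\le C\delta/\eps$, and the equation for $\bar T$ shows that each strand is $C\delta/\eps$-geodesic. This includes the case $|c|=1$. So assume $\eps U>\delta$. Then $\int_J|b|\le C\eps U$, and $|\pi|\ge U/2$ on $J$.

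\emph{Claim: $J$ does not contain $2\lceil1/\eps\rceil+5$ disjoint open intervals on each of which $c$ is connected.} Suppose it does. Let the shortest have length $\ell$, and put the origin of $t$ in it. After a reflection, at least $\lceil1/\eps\rceil+2$ of the others lie to its right. Choose a generic $t_*$ in the last but one. Then $t_*\ge\ell/\eps$ and $|w(0)|\le CU\ell$, so \eqref{eq:virial} gives
$$|w(t_*)-t_*\pi(t_*)|\le C\eps Ut_*.$$
Let $A$ be a large constant. By the pigeonhole principle there is $\sigma\in[\eps U,A^{m^2}\eps U]$ such that each distance $|\pi_i(t_*)-\pi_l(t_*)|$ is either at most $\sigma$ or greater than $A\sigma$. This divides $c$ into classes. If $\eps$ is small in terms of $A$ there are at least two, since $|\pi|\ge U/2$. Strands of different classes are apart at $t_*$, and until two of them meet, each class is isolated. Apply the first inequality in \eqref{eq:virial} and the equation for the mean tangent to each class. This gives $|\pi_i(t)-\pi_i(t_*)|\le C\sigma$ for almost all such $t>t_*$, and hence
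$$|w_i(t)-t\pi_i(t_*)|\le C\sigma t.$$
If $A>2C$, different classes therefore never meet after $t_*$. This contradicts connectedness on the last interval and proves the claim.

Now start from the left end $s_0$ of $J$, and let $s_{l+1}$ be the supremum of all $s$ such that $c$ is not connected on $(s_l,s)$. By the claim, $s_{l+1}>s_l$ until the right end of $J$ is reached. The set $c$ is not connected on $(s_l,s_{l+1})$, but it is connected on $(s_l,s_{l+2})$. By the claim again, the number of steps is bounded. The induction hypothesis applies on each $(s_l,s_{l+1})$.
\end{proof}

\begin{proposition}\label{prop:simple}
Let $V_j$ be varifolds in $O$ with $\int|\Phi_j|\,d\mu_j\le\delta_j$, where $0<\delta_j\to0$, and let $E\subset O$ be compact. Then, for some $K$ and along a subsequence, $V_j$ is $K$-simple with respect to $\delta_j$ on a set containing $E$.
\end{proposition}
\begin{proof}
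By a \emph{view} we mean a subsequence together with rescalings $W_j=(V_j-y_j)/r_j$ converging to some $W$. Here either $y_j=0$ and $r_j=1$, or $r_j\to0$ and $y_j$ stays in a compact subset of $O$. The limit is stationary for $\rho^2dx^2$ or for the Euclidean metric, respectively. Let $q(z)=\lim_{r\to0}\|W\|(B_r(z))/r\le\Lambda$ be the number of arcs of $W$ issuing from $z$.

We show by induction on $q=q(z)$ that in every view $z$ has a neighbourhood, depending only on $W$, on which the varifolds are uniformly simple for large $j$. Simplicity always refers to the original scale. Once the neighbourhood is fixed, we may pass to subsequences. The proposition then follows by a covering argument.

The case $q=0$ follows from (d). Suppose next that the tangent cone of $W$ at $z$ is a multiple of a line. In a small cylinder around $z$, varifold convergence and the coarea formula provide levels near both ends as required in Lemma \ref{lem:slope}, with $m\le C\Lambda$. By (d) the supports avoid the lateral boundary. So Lemma \ref{lem:tube} applies.

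Otherwise the tangent cone $\mathcal C$ consists of rays with distinct directions $e_c$ and multiplicities $m_c$, where $\sum m_c=q$ and $\sum m_ce_c=0$. As it is not a line, $2m_c\le q-1$. Fix a small angle $\gamma$. Choose $r_0$ so small that in $B_{2r_0}(z)$ the varifold $W$ consists of the arcs issuing from $z$, and their tangents differ from the $e_c$ by much less than $\gamma$ and $\eps$. Let
$$s_j=\inf\big\{s>0:\|W_j\|(B_s(y))\ge(q-\tfrac12)s\text{ for some }y\in\bar B_{r_0}(z)\big\}.$$
Then $s_j\to0$. By (c) there are points $z_j\in\bar B_{r_0}(z)$ with
$$\|W_j\|(B_s(z_j))\ge(q-\tfrac12-o(1)-Cs)s\qquad\text{for }2s_j<s<r_0.$$
If $s_j=0$, take for $z_j$ a limit point of admissible centres. All points $z'\neq z$ of $\bar B_{r_0}(z)$ have $q(z')\le q-1$, so $z_j\to z$.

Let $0<\sigma_j\to0$ with $s_j/\sigma_j\to0$, and let $\mathcal C'$ be a limit of $(W_j-z_j)/\sigma_j$. By (c) its length ratios about the origin lie in $[q-\frac12,q]$. Their limits at zero and infinity are integers. So they are constant, and $\mathcal C'$ is a cone with $q$ rays.

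Let $\Gamma_c$ be the open cone with vertex $z_j$, axis $e_c$ and angle $\gamma$. Let $\sigma_j^*$ be the largest distance from $z_j$ of a point of $\operatorname{spt}W_j\cap\bar B_{r_0}(z_j)$ outside $\bigcup\Gamma_c$, or zero if there is none. Then $\sigma_j^*\to0$. Suppose that $\sigma_j\ge\sigma_j^*$. Test the part of $W_j$ in $\Gamma_c$ with constant fields. For radii between $\sigma_j$ and $r\le r_0$, the sum of its outward unit tangents on a sphere about $z_j$ varies by at most $Cr+o(1)$. Let $j\to\infty$ and then $r\to0$. We find that the directions of the rays of $\mathcal C'$ within angle $\gamma$ of $e_c$ add up to $m_ce_c$. So there are at least $m_c$ of them, with equality only if they all equal $e_c$. Since there are $q$ rays in total, $\mathcal C'=\mathcal C$.

The choice $\sigma_j=\sigma_j^*$ would contradict (d). Hence $\sigma_j^*\le Ls_j$ for some $L$, and $\mathcal C'=\mathcal C$ for all sequences $\sigma_j$ as above. Enlarging $L$, we obtain that $W_j$ is as close to $\mathcal C$ as we wish at all positive scales between $Ls_j$ and $1/L$ around $z_j$. Lemmas \ref{lem:slope} and \ref{lem:tube} now apply to the whole part of $W_j$ in $\Gamma_c$ between a level of $(x-z_j)\cdot e_c$ in $(Ls_j,2Ls_j)$ and a level in $(r_0/2,3r_0/4)$. If $s_j=0$, they apply down to the level zero.

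The rest of $\operatorname{spt}W_j\cap B_{r_0/4}(z)$ lies in $\bar B_{3Ls_j}(z_j)$. If $s_j=0$, it has no mass. If $s_j>0$, consider the view $(W_j-z_j)/s_j$. By the definition of $s_j$, every point of its limit has at most $q-1$ arcs. The induction hypothesis and a covering of $\bar B_{3L}$ finish the proof.
\end{proof}

\section{Gradient inequalities}\label{sec:grad}
Until Theorem \ref{thm:grad} the weight $\rho$ remains general, and $F(V)=\int\rho\,d\mu$. Let $d_\rho$ be the distance of the metric $\rho^2dx^2$. Fix $\ell_0>0$ so small that $d_\rho^2$ is analytic on pairs of points less than $3\ell_0$ apart.

\begin{lemma}\label{lem:net}
Let $\delta$ be small and let $V$ be $K$-simple on $\Omega$. Suppose that either $\Omega=O$ and $M$ is compact, or $\Omega=B_r$ for a regular radius $r$. In the second case let $p_i$, $m_i$, $T_i$ be the points on $\partial B_r$, their multiplicities and their outward tangents. Then there is a graph of bounded size whose vertices are distinct points $x=(x_a)$, among them the $p_i$, and whose edges $e$ satisfy $0<|x_{e^+}-x_{e^-}|\le\ell_0$. The function $\mathcal L(x)=\sum_ed_\rho(x_{e^-},x_{e^+})$ satisfies
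$$\Big|\int_\Omega\rho\,d\mu-\mathcal L(x)\Big|\le C\delta^2,\qquad|\nabla_{p_i}\mathcal L-m_i\rho(p_i)T_i|\le C\delta,$$
and $|\nabla_{x_a}\mathcal L|\le C\delta$ at all other vertices.
\end{lemma}
\begin{proof}
Cut the arcs into pieces of length at most $\ell_0$, and take these as edges. By Gronwall's lemma, each piece $\gamma$ has a geodesic $\hat\gamma$ from $\gamma(0)$ with $|\gamma'-\hat\gamma'|\le C\delta$ and $|\gamma-\hat\gamma|(s)\le C\delta s$. Write $\nabla d_\rho(\gamma(0),\cdot)=\rho\xi$. Then $|\xi|=1$, $\xi(\hat\gamma)=\hat\gamma'$ and $|\nabla\xi(y)|\le C/|y-\gamma(0)|$. Thus $|\gamma'-\xi(\gamma)|\le C\delta$. The weighted length of $\gamma$ exceeds the distance of its ends by $\int\rho\,(1-\gamma'\cdot\xi)\le C\delta^2$.

The same holds with the two ends exchanged. So near either end, $\rho$ times the outward tangent of $\gamma$ is within $C\delta$ of the gradient of $d_\rho$ with respect to that end. Now test the restriction of $V$ to $\Omega$ with $\zeta((y-x_a)/\sigma)v$, where $\zeta$ is a bump function with $\zeta(0)=1$ and $v$ is a unit vector, and let $\sigma\to0$. The term containing $\Phi$ tends to zero. The edges ending at $x_a$ contribute $v\cdot\nabla_{x_a}\mathcal L+O(\delta)$, and those passing through $x_a$ contribute $O(\delta)$. By (b) the gradient estimates follow.
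\end{proof}

Below, \emph{definable} means globally subanalytic. We use definable choice, and the fact that a definable function of one variable has a convergent Puiseux expansion at $0^+$, see \cite{DM}. For a fixed graph, $\mathcal L$ is smooth and definable on a bounded open set of vertex positions, described by $0<|x_{e^+}-x_{e^-}|<2\ell_0$ and by confining the vertices to finitely many balls. We also use the following form of the {\L}ojasiewicz inequality, see \cite{Kurdyka}. If $f$ is a definable $C^1$ function on a bounded open set and $c\in\R$, there are $C$ and $\theta\in(0,\frac12]$ with
\begin{equation}\label{eq:loj}
|f-c|\le C|\nabla f|^{1+\theta}\qquad\text{wherever }|f-c|\le1/C.
\end{equation}

\begin{proposition}\label{prop:compact}
Let $E\subset O$ be compact and $c\in\R$. There are $C$ and $\theta\in(0,1)$ such that every varifold supported in $E$ with $|F(V)-c|\le1/C$ satisfies
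$$|F(V)-c|\le C\|\Phi\|_{L^2(\rho\mu)}^{1+\theta}.$$
\end{proposition}
\begin{proof}
Otherwise there are $V_j$ and $\delta_j>\|\Phi_j\|_{L^2}$ with $j\delta_j^{1+1/j}<|F(V_j)-c|\to0$. Then $\delta_j\to0$. Apply Proposition \ref{prop:simple} and Lemma \ref{lem:net}, and pass to a subsequence with a fixed graph. Then \eqref{eq:loj} gives $|F(V_j)-c|\le C\delta_j^{1+\theta}$, a contradiction.
\end{proof}

The next lemma says that the pull of short cables cannot be balanced by a definable energy which is nearly constant.

\begin{lemma}\label{lem:cable}
Let $f$ be a definable $C^1$ function on a bounded open set of vertex positions $x$, and let $p_i$ be some of the vertices. For $t_{il}\ge0$ and $0<\eps<1$ put
$$\ell_{il}=|p_i-p_l|,\qquad P=\tfrac12\sum_{i<l}t_{il}\ell_{il}^2,\qquad Z=\sum_{i<l}t_{il}\ell_{il}\min(\ell_{il},\eps).$$
There are $C$ and $\beta\in(0,1]$, independent of $x$, $t_{il}$ and $\eps$, such that $|f(x)|\le\eps Z$ implies
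$$Z\le C\eps^\beta\big(|\nabla f+\nabla P|+P\big).$$
\end{lemma}
\begin{proof}
Let $W=|\nabla f+\nabla P|+P$, so that $Z\le2W$. Consider the supremum of $Z/W$ over all $(x,t)$ with $Z>0$ and $|f(x)|\le\eps Z$, taken to be zero if there are none. It is a bounded definable function of $\eps$. So it suffices to show that it tends to zero.

If not, there is a definable curve $\eps\mapsto(x,t)$ with $|f|\le\eps Z$ and $Z\ge c_0W>0$. After substituting $\eps=s^q$, the curve $x(s)$ is analytic at $s=0$. If $\ell_{il}(0)=0$, then $(\ell_{il}^2)'\ge\ell_{il}^2/s$ for small $s$. If $\ell_{il}(0)>0$, then $|(\ell_{il}^2)'|\le C\ell_{il}^2$, and the corresponding term of $Z$ is at most $C\eps W$. Hence
$$\nabla P\cdot x'\ge\frac{Z-C\eps W}{2s}-CW,$$
and for small $s$
$$(f\circ x)'=(\nabla f+\nabla P)\cdot x'-\nabla P\cdot x'\le-\frac{c_0W}{4s}.$$
But $f\circ x$ is a Puiseux series, so $s|(f\circ x)'|\le C|f\circ x|\le C\eps W$. This is a contradiction.
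\end{proof}

From now on $\rho=e^{-|x|^2/4}$, which we also regard as a function of $|x|$. A \emph{$\delta$-shrinker} is a varifold in $B_{1/\delta}$ with $\int|\Phi|^2\rho\,d\mu\le\delta^2$.

\begin{theorem}\label{thm:grad}
The set $\cs$ of values of $F$ on one-dimensional shrinkers in $\R^{1+k}$ satisfying \eqref{eq:ratio} is finite. There are $C,\beta>0$, depending only on $k$ and $\Lambda$, such that every $\delta$-shrinker with $0<\delta\le\frac12$ satisfies
$$\dist(F(V),\cs)\le C\delta\,|\log\delta|^{-1-\beta}.$$
\end{theorem}
\begin{proof}
Let $V_j$ be $\delta_j$-shrinkers with $\delta_j\to0$, converging to a shrinker $V_0$, and put $c=F(V_0)$. We show that along a subsequence, for some $C,\beta>0$,
\begin{equation}\label{eq:seq}
|F(V_j)-c|\le C\delta_j|\log\delta_j|^{-1-\beta}.
\end{equation}
This implies the theorem. If $\cs$ were infinite, there would be shrinkers $V_j\to V_0$ with $\delta_j:=|F(V_j)-c|>0$, and their restrictions to $B_{1/\delta_j}$ would violate \eqref{eq:seq}. If the inequality failed with $C=j$ and $\beta=1/j$ for every $j$, we would again contradict \eqref{eq:seq}.

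We omit the index $j$ and assume it is large. Constants may depend on the sequence. Fields of at most linear growth can be used in \eqref{eq:fv} after multiplication by a cut-off $\chi$, supported in $B_{1/\delta}$ and equal to one on $B_{1/(2\delta)}$. The resulting errors are $O(\delta^2)$. We also note that $\int_{|x|\ge s}\rho\,d\mu\le Cs\rho(s)$ for $s\geq1$.

\emph{Step 1: The radial tension.} Write $\omega=x/|x|$ and $T=\cos\vartheta\,\omega+\sin\vartheta\,e$, where $e\perp\omega$ is a unit vector and $0\le\vartheta\le\pi/2$. Put
$$d\nu=\sin^2\vartheta\,d\mu,\qquad a(s)=\frac s2-\frac1s,\qquad Q(s)=\sum_{|p|=s}m_p\cos\vartheta_p.$$
The unweighted first variation in the direction $\omega$ gives, for regular radii $4\le r<s$,
\begin{equation}\label{eq:Q}
Q(r)-Q(s)=\int_{r<|x|<s}a(|x|)\,d\nu-\int_{r<|x|<s}\Phi\cdot\omega\,d\mu .
\end{equation}
The sphere $\partial B_s$ carries at least $\lceil Q(s)\rceil$ points, and $\sin^2\vartheta/\cos\vartheta\ge2(1-\cos\vartheta)$. By the coarea formula, the push-forward of $\nu$ under $|x|$ therefore satisfies
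\begin{equation}\label{eq:int}
|x|_\#\nu\ge2\big(\lceil Q(s)\rceil-Q(s)\big)\,ds.
\end{equation}
For $V_0$ the function $Q\ge0$ is non-increasing. If it were not eventually constant, $\lceil Q\rceil-Q$ would eventually be bounded below by a positive number, and \eqref{eq:Q} would force $Q\to-\infty$. So for some $R_0\ge4$, the varifold $V_0$ has $\nu=0$ outside $B_{R_0-1}$.

\emph{Step 2: A comparison network.} By Step 1 and varifold convergence, $\nu(\{R_0\le|x|\le s\})\to0$ for each fixed $s$. Choose a regular radius $r\in(R_0,R_0+1)$ with a bounded number $m=\sum m_i$ of points $p_i=r\omega_i$, such that
$$N_0:=m-Q(r)=\tfrac12\sum m_i|T_i-\omega_i|^2\to0.$$
By Proposition \ref{prop:simple} we may assume that Lemma \ref{lem:net} applies in $B_r$, with the graph and the $m_i$ independent of $j$. Attach radial rays at the $p_i$, that is, put
$$f=\mathcal L+\sum m_ih(|p_i|),\qquad h(s)=\int_s^\infty\rho.$$
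This function is definable where $|p_i|>1$. Let $G_i=-m_i\rho(r)(T_i-\cos\vartheta_i\,\omega_i)$, and extend $G=(G_i)$ by zero to the other vertices. Then
\begin{equation}\label{eq:G}
|\nabla f+G|\le C(\delta+N_0),\qquad|G|^2\le CN_0.
\end{equation}
From here on $\nu$ is restricted to $\{|x|>r\}$. The function $g=h/\rho$ equals $\int_0^\infty e^{-sy/2-y^2/4}dy$. So $0<g\le2/s$, $0<-g'\le2/s^2$ and $g'=sg/2-1$. Testing with $g(|x|)\omega$ gives
\begin{equation}\label{eq:out}
\int_{|x|>r}\rho\,d\mu=h(r)Q(r)+\int\Big(\frac g{|x|}-g'\Big)\rho\,d\nu+\int_{|x|>r}g\,\Phi\cdot\omega\,\rho\,d\mu+O(\delta^2).
\end{equation}
Since $|\Phi\cdot\omega|\le|\Phi|\sin\vartheta$, we conclude that
\begin{equation}\label{eq:Ff}
|F(V)-f|\le C\Big(\delta^2+N_0+\int|x|^{-2}\rho\,d\nu\Big).
\end{equation}
In particular $f\to c$. Let $\theta$ be the exponent in \eqref{eq:loj} for $f$, and put $\kappa=\theta/4\le\frac18$.

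\emph{Step 3: Growth of the tilt.} Let $N(s)=N_0+\int_{|x|\le s}a\,d\nu$. As $a\geq1$, \eqref{eq:Q} and Young's inequality give, for regular $s$,
\begin{equation}\label{eq:DN}
|m-Q(s)-N(s)|\le\kappa N(s)+\frac{\delta^2}{\kappa\rho(s)}.
\end{equation}
Let $R$ be the smallest radius at which $N\ge\frac12$ or $\rho\le\delta^{1+\theta/2}$, and put
$$\lambda=\rho(R),\qquad\cb=\int\rho\,d\nu.$$
Then $R\to\infty$ and $\lambda\ge\delta^{1+\theta/2}$. In particular $\delta^2\le\lambda^{3/2}$.

For $s<R$ we have $m-Q<1$, so $\lceil Q\rceil\ge m$. By \eqref{eq:int} and \eqref{eq:DN},
$$dN\ge2a\Big((1-\kappa)N-\frac{\delta^2}{\kappa\rho}\Big)ds.$$
Since $\frac34s\le2(1-\kappa)a$ and $2a\le s$, the function $\tilde N=N-4\delta^2/(\kappa\rho)$ satisfies $d\tilde N\ge2(1-\kappa)a\tilde N\,ds$. Integrating up to $R$, we obtain
\begin{equation}\label{eq:N}
N(s)\le\frac{4\delta^2}{\kappa\rho(s)}+\Big(\frac{R\lambda}{\rho(s)}\Big)^{2-2\kappa}\qquad\text{for }r\le s<R.
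\end{equation}
Thus $N_0\le C(\delta^2+\lambda^{2-3\kappa})\le C\lambda^{3/2}$. Moreover $\rho N\le C\lambda^{3/2}$ on $[r,R/2]$, where $\rho\ge\lambda^{1/4}$, and $\rho N\le CR^2\lambda$ on $[r,R)$. Integration by parts yields
$$\int_{|x|\le R/2}\rho\,d\nu\le C\lambda^{4/3},\qquad\cb\le CR^4\lambda.$$
Now \eqref{eq:loj}, \eqref{eq:G} and \eqref{eq:Ff} give
\begin{equation}\label{eq:two}
|f-c|\le C\lambda^{1+\theta/3},\qquad|F(V)-c|\le C\lambda^{1+\theta/3}+C\cb R^{-2}.
\end{equation}

If $\lambda=\delta^{1+\theta/2}$, this implies $|F(V)-c|\le C\delta^{1+\theta/4}$, and we are done. So assume $N(R)\ge\frac12$. As $a\le R/2$ in $B_R$, we then have
\begin{equation}\label{eq:Blow}
\cb\ge\frac\lambda{2R},\qquad|F(V)-c|\le C\cb R^{-2}.
\end{equation}
It remains to prove that, for some $\beta>0$,
\begin{equation}\label{eq:goal}
\cb\le C\delta R^{-\beta}.
\end{equation}
Indeed, then $\lambda\le CR\delta$ and hence $R^2\ge|\log\delta|$. So \eqref{eq:Blow} gives \eqref{eq:seq} with exponent $\beta/2$.

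\emph{Step 4: The outer part acts like cables.} For a smooth map $Y:\R^{1+k}\to\R^{1+k}$, let $X=|x|\big(Y(\omega)-(Y(\omega)\cdot\omega)\omega\big)$. Then $x\cdot X=0$ and
$$\dv_TX=\sin^2\vartheta\,\big(e\cdot DY(\omega)e-Y(\omega)\cdot\omega\big).$$
So \eqref{eq:fv} on $\{|x|>r\}$ gives
\begin{equation}\label{eq:Y}
r\sum G_i\cdot Y(\omega_i)=\int\chi\,(e\cdot DYe)\,\rho\,d\nu+O\big((\delta+\cb)\sup|Y|\big).
\end{equation}

Let $v=(v_i)$ satisfy $|v|\le1$ and $(v_i-v_l)\cdot(p_i-p_l)\ge0$ for all $i,l$. For $0<\eta<1$, the map equal to $v_i+\eta\omega_i$ on a sufficiently small ball around $\omega_i$ is monotone. By the theorem of Debrunner and Flor \cite{DF}, a monotone map with values in a closed ball extends to a monotone map on the whole space with values in the same ball. Mollifying the extension, we obtain a smooth $Y$ with $e\cdot DYe\ge0$, $|Y|\le2$ and $Y(\omega_i)=v_i+\eta\omega_i$. Inserting it in \eqref{eq:Y} and letting $\eta\to0$ gives $G\cdot v\ge-C(\delta+\cb)$.

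These $v$ form the unit ball of the cone dual to the closed convex cone generated by the vectors $\nabla|p_i-p_l|^2$. Hence there are $t_{il}\ge0$ such that, in the notation of Lemma \ref{lem:cable},
\begin{equation}\label{eq:GP}
|G-\nabla P|\le C(\delta+\cb).
\end{equation}
Since $G_i\cdot p_i=0$, we have $2P=\sum\nabla_{p_i}P\cdot p_i\le C(\delta+\cb)$. Also $N_0\le\cb$ by \eqref{eq:Blow}. Together with \eqref{eq:G} this gives
\begin{equation}\label{eq:W}
|\nabla f+\nabla P|+P\le C(\delta+\cb).
\end{equation}

\emph{Step 5: The cables are short.} We have $\rho(R+2)\ge\lambda^{3/2}\ge\delta^2$ and $Q\ge0$, so \eqref{eq:DN} gives $N(R+1)\le C$. By Step 3, $N(R/2)\le C\lambda$. Apply the Cauchy--Schwarz inequality separately inside and outside $B_{R/2}$, and use \eqref{eq:ratio}. This yields
$$\int_{r\le|x|\le R+1}\frac{\sin\vartheta}{|x|}\,d\mu\le CN(R/2)^{1/2}+C\frac{N(R+1)^{1/2}}R\le\frac CR.$$
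By (a), each coordinate $\omega^\alpha$ therefore maps $M\cap\{r\le|x|\le R+1\}$ onto a compact set of measure at most $C/R$. Choose smooth functions $\zeta_\alpha$ with $0\le\zeta_\alpha'\le1$, $\zeta_\alpha'=1$ on this set, and $|\zeta_\alpha|\le C/R$. Use $Y^\alpha(y)=\zeta_\alpha(y^\alpha)$ in \eqref{eq:Y}.

The region $|x|>R+1$ contributes at most $CR\lambda e^{-R/2}\le\cb/2$ to $\cb$. So the integral in \eqref{eq:Y} is at least $\cb/2$. Moreover $|Y(\omega_i)-Y(\omega_l)|\le C\min(\ell_{il},1/R)$. With $\eps=1/R$, we deduce from \eqref{eq:GP} that
$$\cb\le CZ+C(\delta+\cb)/R.$$
Thus either $\cb\le C\delta/R$, or $\cb\le CZ$. In the second case \eqref{eq:two} and \eqref{eq:Blow} show that $|f-c|\le\eps Z$. Lemma \ref{lem:cable}, applied to $f-c$, and \eqref{eq:W} then give $\cb\le CR^{-\beta}(\delta+\cb)$. In both cases \eqref{eq:goal} follows.
\end{proof}

\begin{remark}\label{rem:sharp}
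For large $\Lambda$, Theorem \ref{thm:grad} is false with $\beta>1$. In particular no bound by $C\delta^{1+\theta}$ holds. To see this, let $R$ be large and $J=R\rho(R)$. Take the planar geodesic with $|x|\rho\sin\vartheta=J$, from $\partial B_4$ out to its turning point on $\partial B_R$ and back. Its ends are $O(J)$-close to radial. After a $C^2$ perturbation of size $O(J)$ in $B_4\setminus B_3$, continue each end along a straight line through the origin to infinity. The resulting curve is a $CJ$-shrinker, and its Gaussian length tends to the value $4h(0)\in\cs$ of a double line. By \eqref{eq:Q}, the turning arc has $\int a\,d\nu\ge1$. Since $g(s)\ge c_0/s$, \eqref{eq:out} gives
$$F-4h(0)\ge c_1R^{-3}\rho(R)-CJ^2\ge c_2J|\log J|^{-2}.$$
\end{remark}

\section{Convergence}\label{sec:conv}
Let $F(\tau)=F(\tilde\mu_\tau)$ and $\delta(\tau)^2=\int|\Phi|^2\rho\,d\tilde\mu_\tau$. For bounded smooth $\chi\ge0$ with bounded gradient, the weighted monotonicity formula reads
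\begin{equation}\label{eq:mono}
\int\chi\rho\,d\tilde\mu_{\tau_2}-\int\chi\rho\,d\tilde\mu_{\tau_1}\le\int_{\tau_1}^{\tau_2}\!\!\int\big(\nabla\chi\cdot\Phi-\chi|\Phi|^2\big)\rho\,d\tilde\mu_\tau\,d\tau.
\end{equation}
It holds for every $n$, and follows from Brakke's inequality and the perpendicularity of $\vec H$. In particular $F'\le-\delta^2$ almost everywhere. Applying \eqref{eq:mono} to $1\pm\chi$ gives
\begin{equation}\label{eq:len}
\dd(\tilde\mu_{\tau_1},\tilde\mu_{\tau_2})\le C\int_{\tau_1}^{\tau_2}\delta\,d\tau+F(\tau_1)-F(\tau_2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
The argument also applies to $n=1$, with no symmetry and no axis. Put $E(\tau)=F(\tau)-F(\Sigma)$, which decreases to zero. Choose a compact invariant neighbourhood $A$ of $\operatorname{spt}\Sigma$ which avoids the axis, and $R_0\ge2\sqrt n$ with $A\subset B_{R_0}$. By \eqref{eq:len} and the Cauchy--Schwarz inequality, $\tilde\mu_\tau$ moves by $o(1)$ over time intervals of bounded length as $\tau\to\infty$. Brakke's clearing out lemma \cite[6.3]{Brakke} therefore provides $\eps>0$ with the following property. If $\tau'$ is large and $\dd(\tilde\mu_{\tau'},\Sigma)\le\eps$, then
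$$\operatorname{spt}\tilde\mu_\tau\cap B_{2R_0}\subset A\qquad\text{for }|\tau-\tau'|\le1.$$

Consider almost any such $\tau$. The part of $\tilde\mu_\tau$ outside $B_{2R_0}$ has no boundary. There the field $X=x/|x|^2$ has tangential divergence at most $n/|x|^2\le\frac14$, while $x\cdot X/2=\frac12$. The first variation formula shows that the Gaussian area $F_{\rm out}$ of this part satisfies $F_{\rm out}\le C\delta F_{\rm out}^{1/2}$. Hence $F_{\rm out}\le C\delta^2$.

For $n\ge2$, the part in $A$ is invariant, so in polar coordinates it is a product with the sphere $S^{n-1}$. By slicing, it is the rotation of an integral $1$-varifold in the half space $\{(z,y):z>0,\ y\in\R^k\}$. This varifold has bounded length ratios. Give the half space the analytic weight $|S^{n-1}|z^{n-1}e^{-(z^2+|y|^2)/4}$. Testing with equivariant fields shows that $F$ and $\|\Phi\|_{L^2}$ of the profile, for this weight, equal those of the part in $A$. If $\eps$ is small, Proposition \ref{prop:compact} applies with $c=F(\Sigma)$, and we obtain
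$$E\le C\delta^{1+\theta}.$$
Hence $-(E^{\theta/(1+\theta)})'\ge c_0\delta$ wherever $E>0$. If $E$ vanishes at some time, then $\delta=0$ afterwards.

Choose $\tau_0$ large with $\dd(\tilde\mu_{\tau_0},\Sigma)\le\eps/2$. As long as the inequality for $E$ holds, \eqref{eq:len} gives
$$\dd(\tilde\mu_\tau,\tilde\mu_{\tau_0})\le CE(\tau_0)^{\theta/(1+\theta)}\le\eps/2.$$
By induction over unit time intervals, it holds for almost all $\tau\ge\tau_0$. Thus $\tilde\mu_\tau$ converges, necessarily to $\Sigma$, and $\dd(\tilde\mu_\tau,\Sigma)\le CE(\tau)^{\theta/(1+\theta)}$. Finally, $E'\le-c_0E^{2/(1+\theta)}$ gives $E\le C\tau^{-(1+\theta)/(1-\theta)}$. So any $\alpha<\theta/(1-\theta)$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\psi(s)=s\,(\log(2+1/s))^{1+\beta}$. Restriction to $B_{1/\delta}$ changes $F$ by $O(\delta^2)$, and $F$ is bounded in terms of $\Lambda$. So Theorem \ref{thm:grad} implies
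$$\delta(\tau)\ge c_0\,\psi\big(\dist(F(\tau),\cs)\big)\qquad\text{for almost every }\tau.$$
At almost every time with $F(\tau)\in\cs$ we have $F'=0$, and so $\delta=0$. At almost all other times $\delta\le C|F'|/\psi(\dist(F,\cs))$. As $F$ is monotone and $\cs$ is finite,
$$\int_{\tau_1}^{\tau_2}\delta\,d\tau\le C\int_{F(\tau_2)}^{F(\tau_1)}\frac{dy}{\psi(\dist(y,\cs))}\le C\int_0^\Delta\frac{ds}{\psi(s)}\le C\big(\log(2+1/\Delta)\big)^{-\beta}.$$
With \eqref{eq:len} this proves \eqref{eq:main}.

It follows that $\tilde\mu_\tau$ converges to some $\Sigma$. Since $\delta\to0$ along a sequence of times, $\Sigma$ is a shrinker. For large $\tau$ the excess $E=F-F(\Sigma)$ equals $\dist(F,\cs)$. So $E'\le-c_0E^2$, and $E\le C/\tau$ for large $\tau$. Letting $\tau_2\to\infty$ in \eqref{eq:main} gives the rate $(\log\tau)^{-\beta}$. The rate for compact $\Sigma$ was obtained in the preceding proof.
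\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Consider first a flow in all of $\R^{1+k}$, and translate the given point to $(0,0)$. The parabolic rescaling by a factor $\lambda$ equals, at time $t<0$, the dilation of $\tilde\mu_{2\log\lambda-\log(-t)}$ by $\sqrt{-t}$. By Theorem \ref{thm:main} it converges to $\sqrt{-t}\cdot\Sigma$ as $\lambda\to\infty$. For an ancient flow, \eqref{eq:main} also gives convergence as $\tau\to-\infty$, since $F$ is monotone and bounded.

If the flow is only defined in an open set, we may assume that this set contains $B_1$. Let $\eta$ be a cut-off function supported in $B_1$ and equal to one on $B_{1/2}$, and put $\eta_\tau(x)=\eta(e^{-\tau/2}x)$. Use $\eta_\tau^2$ in \eqref{eq:mono}. The terms containing derivatives of $\eta_\tau$ are supported in $|x|\ge e^{\tau/2}/2$. After absorbing half of the dissipation they are $O(e^{-\tau})$. For a large constant $A$ put
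$$\hat F=\int\eta_\tau^2\rho\,d\tilde\mu_\tau+Ae^{-\tau},\qquad\hat\delta=\Big(\int\eta_\tau^2|\Phi|^2\rho\,d\tilde\mu_\tau\Big)^{1/2}+2e^{-\tau/2}.$$
Then $\hat F$ is non-increasing and $\hat F'\le-c_0\hat\delta^2$. For almost every large $\tau$ with $\hat\delta\le\frac12$, the restriction of $\tilde\mu_\tau$ to $B_{1/\hat\delta}$ is a $\hat\delta$-shrinker of Gaussian length $\hat F+O(\hat\delta^2)$. As in the proof of Theorem \ref{thm:main}, we obtain $\int^\infty\hat\delta\,d\tau<\infty$. By \eqref{eq:mono}, $\int\chi\rho\,d\tilde\mu_\tau$ then converges for every compactly supported smooth $\chi\ge0$. So the tangent flow is unique.

In all cases the Gaussian density lies in the finite set $(4\pi)^{-1/2}\cs$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AA} W.\,K. Allard and F.\,J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. 34 (1976).
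\bibitem{AV} S.\,B. Angenent and J.\,J.\,L. Vel\'azquez, \emph{Asymptotic shape of cusp singularities in curve shortening}, Duke Math. J. 77 (1995).
\bibitem{BMMS} G. Bouchitt\'e, O. Mattei, G.\,W. Milton and P. Seppecher, \emph{On the forces that cable webs under tension can support and how to design cable webs to channel stresses}, Proc. R. Soc. A 475 (2019).
\bibitem{Brakke} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem{BFK} D. Burago, S. Ferleger and A. Kononenko, \emph{Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. 147 (1998).
\bibitem{CS} O. Chodosh and F. Schulze, \emph{Uniqueness of asymptotically conical tangent flows}, Duke Math. J. 170 (2021).
\bibitem{CSSZ} K. Choi, D.-H. Seo, W.-B. Su and K.-W. Zhao, \emph{Uniqueness of tangent flows at infinity for finite-entropy shortening curves}, preprint, 2024.
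\bibitem{CM} T.\,H. Colding and W.\,P. Minicozzi II, \emph{Uniqueness of blowups and {\L}ojasiewicz inequalities}, Ann. of Math. 182 (2015).
\bibitem{DF} H. Debrunner and P. Flor, \emph{Ein Erweiterungssatz f\"ur monotone Mengen}, Arch. Math. 15 (1964).
\bibitem{DS} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011).
\bibitem{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).
\bibitem{FH} H. Fang and Y. Han, \emph{Uniqueness of tangent flows in mean curvature flow (I), (II)}, arXiv:2611.22105 and arXiv:2611.36928.
\bibitem{Huisken} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem{Ilmanen} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
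\bibitem{Kurdyka} K. Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).
\bibitem{LZ} T.-K. Lee and X. Zhao, \emph{Uniqueness of conical singularities for mean curvature flows}, arXiv:2301.10883.
\bibitem{MNPS} C. Mantegazza, M. Novaga, A. Pluda and F. Schulze, \emph{Evolution of networks with multiple junctions}, arXiv:1611.08254.
\bibitem{OAI} OpenAI, \emph{Uniqueness of tangent flows at the first singular time of embedded surface mean-curvature flow}, preprint, 2026, github.com/openai/math.
\bibitem{PP} A. Pluda and M. Pozzetta, \emph{On the uniqueness of nondegenerate blowups for the motion by curvature of networks}, arXiv:2204.11675.
\bibitem{Schulze} F. Schulze, \emph{Uniqueness of compact tangent flows in Mean Curvature Flow}, J. Reine Angew. Math. 690 (2014).
\bibitem{Simon} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
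\bibitem{SimonGMT} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{TW} Y. Tonegawa and N. Wickramasekera, \emph{The blow up method for Brakke flows: networks near triple junctions}, arXiv:1504.01212.
\bibitem{Vaserstein} L.\,N. Vaserstein, \emph{On systems of particles with finite-range and/or repulsive forces}, Comm. Math. Phys. 69 (1979).
\bibitem{Zhu} J.\,J. Zhu, \emph{{\L}ojasiewicz inequalities, uniqueness and rigidity for cylindrical self-shrinkers}, preprint, 2020.
\end{thebibliography}

\end{document}
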